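\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\xc}{\operatorname{xc}}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A Nearly Cubic Lower Bound for Linear Programming\\ Formulations of the Spanning Tree Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Many routing and network design models require a set of edges to contain a spanning tree. On a complete graph with vertex set $V$, the formulations of Wong and Martin express this with $O(|V|^3)$ linear inequalities. Whether a smaller formulation exists is a long-standing question, for which only the trivial lower bound $\Omega(|V|^2)$ has been available. We prove that every extended formulation of the spanning tree polytope has $|V|^{3-o(1)}$ inequalities, which determines the exponent. The same bound follows for forests, connected spanning subgraphs and arborescences. It also shows that the mixed-integer formulation of Carr and Simonetti for the Graphical Traveling Salesman Problem has essentially the smallest size that its choice of integer variables allows.

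\medskip\noindent
\textbf{Keywords:} Linear Program $\cdot$ Extended Formulation $\cdot$ Spanning Tree Polytope $\cdot$ Nonnegative Rank $\cdot$ Graphical Traveling Salesman Problem
\end{abstract}

\section{Introduction}

The minimum spanning tree problem is among the oldest problems of combinatorial optimization, and its constraints appear inside many harder ones. Edmonds \cite{Ed} described the convex hull of the spanning trees of a graph $G=(V,E)$ by exponentially many inequalities. With additional variables, $O(|V||E|)$ inequalities are enough, by the constructions of Wong \cite{Wong} and Martin \cite{Martin}.

One use of these constructions is in the Graphical Traveling Salesman Problem (GTSP) of Cornu\'ejols, Fonlupt, and Naddef \cite{CFN}, where a tour may repeat cities and edges. Carr and Simonetti \cite{CS} formulate it by combining parity constraints with Martin's tree constraints. They save a constant factor by fixing many flow variables to zero, but on a dense graph the tree constraints still have cubic size. It is natural to ask whether a different idea could save much more.

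For special graphs it can. Williams \cite{Wil} found a linear-size formulation for planar graphs, and Aprile et al.\ \cite{AFHJW} obtained size $O(|V|^{3/2})$ for every proper minor-closed class. For the complete graph the question is a well-known open problem \cite{KT1,KT2}. Although exponential lower bounds are known for the traveling salesman and matching polytopes \cite{FMPTW,Roth}, to our knowledge the best lower bound for spanning trees has been the dimension of the polytope, $\Omega(|V|^2)$. Khoshkhah and Theis showed that the usual combinatorial methods cannot do much better: fooling sets give at most $O(|V|^2)$ \cite{KT1}, and rectangle coverings at most $O(|V|^2\log|V|)$ \cite{KT2}.

This paper shows that $|V|^{3-o(1)}$ inequalities are necessary. No assumption is made about symmetry, the coefficients, or the meaning of the additional variables.

\section{Basic Formulations}

Unless stated otherwise, $G=(V,E)$ is a complete graph. We use the following notation:
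\[
\begin{array}{rl}
E(S) & \mbox{: The edges with both ends in the vertex set $S$.}\\
t(F) & \mbox{: The sum of $t_e$ over $e\in F$.}\\
T[S] & \mbox{: The subgraph of the tree $T$ induced by $S$.}\\
{[n]} & \mbox{: The set $\{1,\dots,n\}$.}\\
\one(\cdot) & \mbox{: The indicator of an event.}
\end{array}
\]
An \emph{extended formulation} of a polyhedron $P$ is a system of linear equations and inequalities whose solution set projects onto $P$. Its \emph{size} is the number of inequalities, including bounds on variables. The smallest possible size is the \emph{extension complexity} $\xc(P)$. It does not increase when we add equations or take a linear image.

\subsection{Spanning Trees}

The spanning tree polytope is given by \cite{Ed}
\[
\begin{array}{ll}
t(E)=|V|-1, & \\
t(E(S))\le |S|-1 & \forall S\subseteq V,\ S\ne\emptyset,\\
t_e\ge 0 & \forall e\in E.
\end{array}
\]
Martin's formulation orients the tree toward each possible root $u$, using a variable $\phi^u_{vw}$ for each root and arc:
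\[
\begin{array}{ll}
t_{vw}=\phi^u_{vw}+\phi^u_{wv} & \forall u\in V,\ vw\in E,\\[2pt]
\sum_{w}\phi^u_{vw}=\one(v\ne u) & \forall u,v\in V,\\[2pt]
\phi\ge0. &
\end{array}
\]
The inequality for $S$ follows by choosing any root $u\in S$, since
\begin{equation}\label{martin}
|S|-1-t(E(S))=\sum_{v\in S,\ w\notin S}\phi^u_{vw}.
\end{equation}
A single orientation, of size $O(|V|^2)$, already gives $t(E(S))\le|S|$. The other roots serve only to lower the right-hand side by one. Our main theorem says that this last unit costs a factor of nearly $|V|$, even if a small error is allowed.

\begin{theorem}\label{main}
For every $0<\eps\le1$ the following holds when $|V|$ is sufficiently large. Let $P\subseteq\mathbb{R}^E$ be a polyhedron that contains the incidence vectors of all spanning trees, and whose points satisfy
\begin{equation}\label{loose}
t(E(S))\le|S|-1+\frac{\eps}{5}\qquad\forall S\subseteq V,\ S\ne\emptyset.
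\end{equation}
Then $\xc(P)\ge|V|^{3-\eps}$. In particular, the spanning tree polytope of the complete graph has extension complexity $|V|^{3-o(1)}$.
\end{theorem}

\subsection{From Formulations to Factorizations}

Fix $\eps$ and put $\zeta=\eps/5$. Until the end of section~\ref{bound}, suppose that Theorem~\ref{main} fails for arbitrarily large $|V|$, and write $n=\lfloor|V|/2\rfloor$. All asymptotic notation refers to $n\to\infty$ along these values. Implied constants and rates of convergence depend only on $\eps$.

The slack of a tree $T$ in (\ref{loose}) is
\[
M(S,T)=(\mbox{number of components of }T[S])-1+\zeta.
\]
We use the factorization argument of Yannakakis \cite{Yan}. Choose a solution of the extended formulation above each tree. By Farkas' lemma, the slack of (\ref{loose}) is a nonnegative combination of the slacks of the formulation and the constant $1$. Hence
\begin{equation}\label{factor}
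M(S,T)=\sum_{i=1}^N a_i(S)\,b_i(T),\qquad N=O(n^{3-\eps}),
\end{equation}
with nonnegative functions $a_i$ and $b_i$. Discard zero terms and scale so that $\max_S a_i(S)=1$. Since $M\le 3n$, we have
\[
0\le a_i\le1,\qquad 0\le b_i\le 3n.
\]
We also set $a_i(\emptyset)=0$.

\section{New Test Instances}\label{tests}

The idea of the proof is that (\ref{factor}) must resemble (\ref{martin}). Each term of (\ref{martin}) involves one tree edge and one root, and the same root is used for all edges. In a factorization with far fewer than $n^3$ terms, a typical edge has only a short list of vertices that can act as its root. We keep $S$ away from the few vertices that appear in many lists. The lists of a bounded number of random edges then have nothing in common, and this will be incompatible with the values of $M$.

We use the constants
\[
\ell=\lfloor2/\eps\rfloor+1,\qquad h=2\ell+2,\qquad \kappa=\frac{\eps}{40h(2h+2)},\qquad d=\lceil8/\kappa\rceil,
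\]
and the parameters
\[
R=n^{\kappa},\quad p=R^{-(2h+2)},\quad r=Rp,\quad \eta=p^{4h}=n^{-\eps/10},\quad q=\ln n,\quad \gamma=1/q.
\]
Note that $R^h\sqrt r=R^{-1/2}$ and $(\ell+1)\zeta\le4/5$.

\subsection{Two Stars Joined by a Path}

Identify $2n$ of the vertices with $[n]\times\{\pm1\}$. The first coordinate of a vertex is its \emph{label}. A \emph{spine} is a sequence $\sigma=(\sigma_0,\dots,\sigma_{2\ell+1})$ of $h$ distinct labels. Let $\Omega$ be the set of pairs $(\sigma,g)$, where $\sigma$ is a spine and $g\in\{\pm1\}^n$, with the uniform distribution. Each pair defines a spanning tree $T(\sigma,g)$:
\begin{itemize}
\item The vertices $v_j=(\sigma_j,g_{\sigma_j})$ form a path $v_0,v_1,\dots,v_{2\ell+1}$.
\item Every other vertex of the form $(u,g_u)$ is a leaf attached to $v_0$.
\item Every vertex $(u,-g_u)$ is a leaf attached to $v_{2\ell+1}$.
\end{itemize}
If $|V|$ is odd, the remaining vertex is attached to $v_0$ and plays no further part. We regard each $b_i$ as a function on $\Omega$.

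\subsection{The Vertex Sets}

A set $K\subseteq[n]$ of allowed labels will be chosen in section~\ref{cells}. Let $\Omega_K$ consist of the pairs whose spine uses only labels in $K$. A \emph{rule} $\theta$ assigns a vector $\theta(\sigma)\in\{\pm1\}^K$ to every spine.

Let $s$ contain each label of $K$ independently with probability $p$, independently of $(\sigma,g)$. For a rule $\theta$ and a set $Z\subseteq\{0,\dots,2\ell+1\}$ of omitted positions, define the random set
\[
S(Z,\theta)=\{v_j: j\notin Z\}\ \cup\ \{(u,\theta_u(\sigma)g_u): u\in s,\ u\mbox{ not on }\sigma\}.
\]
A sampled label $u$ thus contributes a leaf at $v_0$ if $\theta_u(\sigma)=1$, and a leaf at $v_{2\ell+1}$ otherwise. Counting components gives the following values of $M(S(Z,\theta),T(\sigma,g))$, for every outcome of $(\sigma,g,s)$:
\begin{equation}\label{values}
\begin{array}{ll}
\zeta & \mbox{if } Z=\emptyset,\\
1+\zeta & \mbox{if $Z$ is one position, or two consecutive positions, in } \{1,\dots,2\ell\},\\
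\zeta & \mbox{if } Z=\{0,1\}\mbox{ and }\theta\equiv-1,\\
\zeta & \mbox{if } Z=\{2\ell,2\ell+1\}\mbox{ and }\theta\equiv+1.
\end{array}
\end{equation}
Call $Z$ \emph{interior} if it is of one of the first two kinds. For interior $Z$, the slack is at most $2$ under every rule.

\section{A Nearly Cubic Lower Bound}\label{bound}

The tools in this section have several precedents. Splitting a function into pieces that are fixed on a few coordinates and spread out on the others comes from work on lifting theorems \cite{GLMWZ,GPW,KMR}; see also the spread approximations of Kupavskii and Zakharov \cite{KZ}. Chan, Lee, Raghavendra, and Steurer \cite{CLRS} proved lower bounds for linear programs by isolating the few coordinates that matter to a function of high entropy. Comparing different nonzero slack values is central to the work of Rothvoss \cite{Roth} and of G\"o\"os, Jain, and Watson \cite{GJW}. Here we combine these tools with a set $K$ and a sequence of rules that are chosen according to the factorization.

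\subsection{Two Fourier Estimates}

For a real function $F$ on a cube $\{\pm1\}^m$, write $\chi_Q(\tau)=\prod_{u\in Q}\tau_u$ and $\widehat F(Q)=\Ex[F\chi_Q]$. Norms are taken with respect to the uniform probability measure. We need the two standard forms of the hypercontractive inequality \cite{Bon}, \cite[Chapters 9 and 10]{OD}. For $q\ge2$ and $0\le\rho\le1$,
\begin{equation}\label{hyper}
\|F\|_q^2\le\sum_Q(q-1)^{|Q|}\widehat F(Q)^2,
\qquad
\sum_Q\rho^{|Q|}\widehat F(Q)^2\le\|F\|_{1+\rho}^2.
\end{equation}
Below, a quotient $0/0$ is read as $0$.

\begin{lemma}\label{level}
Let $F_\xi:\{\pm1\}^m\to[0,U]$ depend on a random parameter $\xi$, and let $\mu_\xi$ be its mean over the cube. If $\Ex_\xi\,\mu_\xi\le\mu$, then
\[
\sum_Q q^{-|Q|}\,\Ex_\xi\!\left[\frac{\widehat F_\xi(Q)^2}{\mu_\xi}\right]\le U^{2/q}\mu^{1-2/q}.
\]
\end{lemma}

\begin{proof}
Take $\rho=1/q$. If $\mu_\xi>0$, then
\[
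\|F_\xi\|_{1+\rho}^2\le(U^\rho\mu_\xi)^{2/(1+\rho)}\le\mu_\xi^2\,(U/\mu_\xi)^{2\rho}.
\]
Apply the second inequality of (\ref{hyper}) and divide by $\mu_\xi$. The claim follows by averaging, since $x\mapsto x^{1-2/q}$ is concave and increasing.
\end{proof}

The next lemma says that an average of functions, each depending only on a well-spread random set of signs, is almost constant.

\begin{lemma}\label{flat}
Let $s$ be a random set, and let $F_s:\{\pm1\}^m\to[0,U]$ depend only on coordinates that belong to $s$. Let $\mu_s$ be its mean. Suppose that $\Lambda\ge1$, that $q^2r\le1$, and that
\[
\Ex_s[\mu_s\one(Q\subseteq s)]\le\Lambda r^{|Q|}\qquad\forall Q\subseteq[m].
\]
Then $f=\Ex_sF_s$ satisfies $\|f-\Ex f\|_q\le\Lambda q\sqrt r\,U^{1/q}$.
\end{lemma}

\begin{proof}
We have $\widehat F_s(Q)=0$ unless $Q\subseteq s$. By Cauchy--Schwarz,
\[
\widehat f(Q)^2\le\Ex_s[\mu_s\one(Q\subseteq s)]\ \Ex_s\!\left[\frac{\widehat F_s(Q)^2}{\mu_s}\right]
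\le\Lambda r^{|Q|}\,\Ex_s\!\left[\frac{\widehat F_s(Q)^2}{\mu_s}\right].
\]
For $Q\ne\emptyset$ we have $(qr)^{|Q|}\le q^2r\cdot q^{-|Q|}$. The first inequality of (\ref{hyper}) and Lemma~\ref{level}, with $\mu=\Lambda$, now give
\[
\|f-\Ex f\|_q^2\le\sum_{Q\ne\emptyset}q^{|Q|}\widehat f(Q)^2
\le\Lambda q^2r\cdot U^{2/q}\Lambda^{1-2/q}\le\Lambda^2q^2r\,U^{2/q}.\qedhere
\]
\end{proof}

\subsection{Removing Popular Roots}\label{cells}

For a function $b$ on $\Omega$, let $\widehat b_\sigma(Q)$ be the Fourier coefficients of $g\mapsto b(\sigma,g)$, and define
\[
\Inf_Q(b)=\Ex_\sigma|\widehat b_\sigma(Q)|.
\]
Suppose $0\le b\le3n$ and $\beta=\Ex b\ge n^{-8}$. Cauchy--Schwarz gives $\Inf_Q(b)^2\le\beta\,\Ex_\sigma[\widehat b_\sigma(Q)^2/\widehat b_\sigma(\emptyset)]$. Since $n^{1/q}=e$, Lemma~\ref{level} yields
\begin{equation}\label{fewinf}
\sum_{|Q|\le d}\Inf_Q(b)^2=O(q^d\beta^2).
\end{equation}

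We divide the terms of (\ref{factor}) into \emph{cells}. A cell $\nu$ consists of:
\begin{itemize}
\item an index $i(\nu)\in[N]$;
\item a set $I_\nu$ of at most three \emph{pinned} positions, with a prescribed vertex for each;
\item a \emph{region} $\Omega_\nu\subseteq\Omega$, possibly empty, on which $v_j$ is the prescribed vertex for every $j\in I_\nu$;
\item a set $J_\nu\subseteq[n]$ of labels, called its \emph{roots}.
\end{itemize}
Write $a_\nu=a_{i(\nu)}$, let $b_\nu$ equal $b_{i(\nu)}$ on $\Omega_\nu$ and zero elsewhere, and put $\beta_\nu=\Ex b_\nu$. The cell is \emph{active} if $|I_\nu|\le2$ and $\beta_\nu\ge n^{-8}$.

\begin{lemma}\label{celllemma}
For large $n$, there are a set $K$ of $(1-o(1))n$ labels and a family of at most $n^{3-2\eps/3}$ cells with the following properties.
\begin{itemize}
\item[(a)] For each $i$, the regions of the cells with index $i$ partition $\Omega_K$.
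\item[(b)] Every label in $K$ is a root of fewer than $n^{2-\eps/2}$ cells.
\item[(c)] If $\nu$ is active, $j\notin I_\nu$ and $u\in[n]$, then $\Ex[b_\nu\one(\sigma_j=u)]\le2\eta\beta_\nu$.
\item[(d)] If $\nu$ is active, $|Q|\le d$ and $Q\not\subseteq J_\nu$, then $\Inf_Q(b_\nu)\le\gamma\beta_\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with $K=[n]$ and one cell for each index, with region $\Omega$, no pinned positions and no roots. Apply the following operations, in any order, for as long as possible.
\begin{itemize}
\item \emph{Split.} Suppose $\nu$ is active and $\Ex[b_\nu\one(v_j=v)]\ge\eta\beta_\nu$ for some $j\notin I_\nu$ and some vertex $v$. Move the part of $\Omega_\nu$ where $v_j=v$ to a new cell, a child of $\nu$. The child inherits the index and pins of $\nu$, also pins position $j$ to $v$, and has no roots.
\item \emph{Record.} If $\nu$ is active, $|Q|\le d$, $Q\not\subseteq J_\nu$ and $\Inf_Q(b_\nu)\ge\gamma\beta_\nu$, add the labels of $Q$ to $J_\nu$.
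\item \emph{Delete.} If $u\in K$ is a root of at least $n^{2-\eps/2}$ cells, remove $u$ from $K$. Remove from every region the pairs whose spine contains $u$.
\end{itemize}
Property (a) is preserved, and (b)--(d) hold when no operation applies. It remains to count the operations. Once a cell exists, its function $b_\nu$ can only decrease and its set $J_\nu$ can only grow.

A split multiplies $\beta_\nu$ by at most $1-\eta$, and it occurs only while $n^{-8}\le\beta_\nu\le3n$. So a cell has $O(q/\eta)$ children. Cells with three pins are never split, and therefore the total number of cells is
\[
O(Nq^3\eta^{-3})=O(q^3n^{3-7\eps/10}).
\]

Divide the record operations at one cell into phases. A new phase begins with the first such operation, and with any later one at which $\beta_\nu$ is less than $1-\gamma/4$ times its value at the start of the current phase. There are $O(q/\gamma)$ phases. Let $b^0$ be the function at the start of a phase, and let $\beta^0$ be its mean. If $Q$ is recorded during this phase, when the function is $b_\nu$, then
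\[
\Inf_Q(b^0)\ge\Inf_Q(b_\nu)-\Ex(b^0-b_\nu)\ge\gamma\Big(1-\frac\gamma4\Big)\beta^0-\frac\gamma4\beta^0\ge\frac\gamma2\beta^0.
\]
No set is recorded twice at the same cell, so by (\ref{fewinf}) a phase has $O(q^d/\gamma^2)$ operations. Thus $|J_\nu|=O(q^{d+4})$.

For large $n$, both the number of cells and $\sum_\nu|J_\nu|$ are therefore at most $n^{3-2\eps/3}$ throughout. At most $n^{3-2\eps/3}/n^{2-\eps/2}=n^{1-\eps/6}$ labels are deleted, and the process terminates.
\end{proof}

Fix $K$ and the cells from now on. Define the \emph{contribution} of a cell by
\[
m_\nu(Z,\theta)=\Ex_{\sigma,g,s}\big[a_\nu(S(Z,\theta))\,b_\nu(\sigma,g)\big].
\]
By (\ref{factor}) and property (a), in each case listed in (\ref{values}) we have
\begin{equation}\label{total}
\sum_\nu m_\nu(Z,\theta)=(\mbox{the value in (\ref{values})})\cdot\Pr(\Omega_K),
\qquad \Pr(\Omega_K)=1-o(1).
\end{equation}
The region of a cell with three pins has probability $O(n^{-3})$, so the union of these regions has probability $o(1)$. For interior $Z$ the slack is at most $2$, and hence
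\begin{equation}\label{three}
\sum_{\nu:\,|I_\nu|=3}m_\nu(Z,\theta)=o(1)\qquad\mbox{for interior $Z$ and every rule $\theta$.}
\end{equation}

\subsection{What a Cell Can Detect}

We now show that, up to a small error, each remaining cell sees $Z$ only at its pinned positions and sees $\theta$ only at its roots. A spine \emph{occurs} in $\nu$ if it belongs to some pair in $\Omega_\nu$. Two rules $\theta,\theta'$ \emph{agree for} $\nu$ if $\theta(\sigma)$ and $\theta'(\sigma)$ coincide on $J_\nu\cap K$ for every spine $\sigma$ that occurs in $\nu$. A rule is \emph{constant} if it does not depend on $\sigma$.

\begin{lemma}\label{approx}
Let $\nu$ be active and let $Z_0\subseteq I_\nu$. There are a number $w\ge0$ and a real function $H$ of rules such that:
\begin{itemize}
\item[(i)] $|m_\nu(Z,\theta)-H(\theta)|\le o(1)\,w+3n^{-6}$ for every rule $\theta$ and every $Z$ with $Z\cap I_\nu=Z_0$;
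\item[(ii)] $H(\theta)=H(\theta')$ whenever $\theta$ and $\theta'$ agree for $\nu$;
\item[(iii)] the average of $H$ over the $2^{|K|}$ constant rules is $w$.
\end{itemize}
The $o(1)$ is uniform in $\nu$, $Z$ and $\theta$.
\end{lemma}

\begin{proof}
Write $b=b_\nu$ and $\beta=\beta_\nu$. Let $K'$ be $K$ without the labels of the pinned vertices. In this proof, $s$ contains each label of $K'$ independently with probability $p$, and $\tau\in\{\pm1\}^{K'}$ is uniform and independent of $s$. Put
\[
a(s,\tau)=a_\nu\big(\{v_j:j\in I_\nu\setminus Z_0\}\cup\{(u,\tau_u):u\in s\}\big),
\]
where the $v_j$ are the prescribed vertices. This function depends on $\tau$ only through its coordinates in $s$.

For a spine $\sigma$ occurring in $\nu$, let $W\subseteq K'$ be its labels at unpinned positions, and let $Y\subseteq W$ be those whose positions are not in $Z$. Set $\tau^*_u=g_u$ for $u\in W$, and $\tau^*_u=\theta_u(\sigma)g_u$ for $u\in K'\setminus W$. Then
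\begin{equation}\label{rewrite}
m_\nu(Z,\theta)=\Ex_{\sigma,g}\Big[b(\sigma,g)\ \Ex_s\big[a(s,\tau^*)\mid s\cap W=Y\big]\Big].
\end{equation}
For fixed $\sigma$ and uniform $g$, the vector $\tau^*$ is uniform, whatever the rule may be.

\medskip\noindent\emph{Step 1: splitting $a$ into spread pieces.}
Start with the remainder $a'=a$. While $\Ex a'\ge n^{-8}$, choose $C\subseteq K'$ and $\omega\in\{\pm1\}^C$, with $|C|$ as large as possible, such that
\[
\Ex[a'\,\one(C\subseteq s,\ \tau_C=\omega)]\ge(r/2)^{|C|}\,\Ex a'.
\]
The empty set qualifies, so a choice exists. Remove the \emph{piece} $a'\,\one(C\subseteq s,\ \tau_C=\omega)$ from $a'$. The support of $a'$ shrinks, so this process ends. It depends on $\nu$ and $Z_0$ only. The event $s\cap W=Y$ has probability at least $p^h\ge1/n$, so the final remainder contributes at most $3n\cdot n\cdot n^{-8}=3n^{-6}$ to (\ref{rewrite}).

Consider one piece, and let $\alpha$ be its mean. Since $a'\le1$,
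\[
(p/2)^{|C|}\ge\alpha\ge(r/2)^{|C|}n^{-8}.
\]
Thus $R^{|C|}\le n^8$, so $|C|\le d$ and $\alpha\ge n^{-O(1)}$. Write the piece as
\[
\alpha\,D(\tau)A(s,\tau),\qquad D(\tau)=2^{|C|}\one(\tau_C=\omega),
\]
where $A$ depends on $\tau$ only through its coordinates in $s\setminus C$. Then $0\le A\le n^{O(1)}$ and $\Ex A=1$. By maximality of $C$, a nonempty set $Q\subseteq K'\setminus C$ with any specified signs accounts for at most a fraction $(r/2)^{|Q|}$ of the piece. Summing over the signs gives
\begin{equation}\label{spread}
\Ex[A\,\one(Q\subseteq s)]\le r^{|Q|}\qquad\forall Q\subseteq K'\setminus C.
\end{equation}
Steps 2--4 concern this one piece.

\medskip\noindent\emph{Step 2: the exceptional labels.}
The function $DA$ is a probability density with respect to the independent coordinates $(\one(u\in s),\tau_u)$, $u\in K'$. Its relative entropy is $O(q)$, because it is bounded by $n^{O(1)}$. Call a nonempty set of at most $h$ labels \emph{biased} if the marginal density on these coordinates differs from $1$ by more than $\gamma$ at some point. Such a point has probability at least $(p/2)^h$ under the product measure. By Pinsker's inequality, the marginal on a biased set has relative entropy $\Omega(\gamma^2p^{2h})$.

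Relative entropy with respect to a product measure is at least the sum of the relative entropies of marginals on disjoint sets. A maximal family of disjoint biased sets therefore has $O(q^3p^{-2h})$ members. Let $X$ be the union of this family and $C$. Every biased set meets $X$.

Call a spine occurring in $\nu$ \emph{good} if $W\cap X=\emptyset$, and \emph{bad} otherwise. Lemma~\ref{celllemma}(c) gives
\begin{equation}\label{bad}
\Ex[b\,\one(\sigma\mbox{ is bad})]\le2h\eta|X|\beta=O(q^3p^{2h})\,\beta.
\end{equation}

\medskip\noindent\emph{Step 3: averaging over $s$.}
Define $f_\sigma(\tau)=\Ex_s[A(s,\tau)\mid s\cap W=Y]$. Suppose first that $\sigma$ is good, and fix $\tau_W$. Since $W$ is not biased and is disjoint from $C$, the mean of $f_\sigma$ over the other signs is within $\gamma$ of $1$. For $Q\subseteq K'\setminus(C\cup W)$, inequality (\ref{spread}) gives
\[
\Ex\big[A\,\one(Q\subseteq s)\mid s\cap W=Y,\ \tau_W\big]
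\le\frac{r^{|Q|+|Y|}}{p^{|Y|}(1-p)^h2^{-h}}\le(4R)^h\,r^{|Q|}.
\]
Apply Lemma~\ref{flat} to the signs outside $C\cup W$, with the conditional distribution of $s$ and with $\Lambda=(4R)^h$. Here $U=n^{O(1)}$, so $U^{1/q}=O(1)$. The resulting estimate holds for every $\tau_W$, and hence
\begin{equation}\label{goodnorm}
\|f_\sigma-1\|_q\le\gamma+O(qR^{-1/2})=o(1)\qquad\mbox{for good }\sigma.
\end{equation}
For bad $\sigma$, use $0\le f_\sigma\le p^{-h}\,\Ex_sA(s,\cdot)$. Lemma~\ref{flat}, with unconditioned $s$ and $\Lambda=1$, shows that $\|\Ex_sA(s,\cdot)\|_q\le1+o(1)$. Thus
\begin{equation}\label{badnorm}
\|f_\sigma\|_q=O(p^{-h})\qquad\mbox{for bad }\sigma.
\end{equation}

\medskip\noindent\emph{Step 4: averaging over the tree.}
If $0\le b'\le3n$ and $\Ex b'\le\mu$, where $\mu\ge n^{-O(1)}$, then
\[
\|b'\|_{q/(q-1)}\le(3n)^{1/q}\mu^{1-1/q}=O(\mu).
\]
Apply H\"older's inequality on $\Omega$, separately to the good and the bad spines. We have $D\le2^d$, and $D(\tau^*)=D(\theta(\sigma)g)$ for good $\sigma$, where the product is coordinatewise. By (\ref{bad})--(\ref{badnorm}),
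\[
\Ex\Big[b\,\big|D(\tau^*)f_\sigma(\tau^*)-D(\theta(\sigma)g)\big|\Big]
\le o(1)\,\beta+O(p^{-h})\cdot O(q^3p^{2h})\,\beta=o(1)\,\beta.
\]
Next, expanding $D(\tau)=\prod_{u\in C}(1+\omega_u\tau_u)$ gives
\[
\Ex\big[b\,D(\theta(\sigma)g)\big]=\sum_{Q\subseteq C}\chi_Q(\omega)\,\Ex_\sigma\big[\chi_Q(\theta(\sigma))\,\widehat b_\sigma(Q)\big].
\]
By Lemma~\ref{celllemma}(d), the terms with $Q\not\subseteq J_\nu$ have total absolute value at most $2^d\gamma\beta=o(1)\,\beta$. So the piece contributes to (\ref{rewrite}) an amount within $o(1)\,\alpha\beta$ of $\alpha$ times the sum over $Q\subseteq C\cap J_\nu$.

Finally, index the pieces by $k$ and define
\[
w=\beta\sum_k\alpha_k,\qquad
H(\theta)=\sum_k\alpha_k\sum_{Q\subseteq C_k\cap J_\nu}\chi_Q(\omega_k)\,\Ex_\sigma\big[\chi_Q(\theta(\sigma))\,\widehat b_\sigma(Q)\big].
\]
Adding the estimates for the pieces and the remainder proves (i). Property (ii) holds because $\widehat b_\sigma=0$ unless $\sigma$ occurs in $\nu$. Averaging over constant rules leaves only the terms with $Q=\emptyset$, which proves (iii).
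\end{proof}

The errors stay small when they are added over all cells.

\begin{lemma}\label{local}
Let $Z$ be interior, let $Z'$ be any set of positions, and let $\theta,\theta'$ be rules. Let $\mathcal N$ be a family of cells with at most two pins each. Suppose that for every $\nu\in\mathcal N$ we have $Z\cap I_\nu=Z'\cap I_\nu$, and that $\theta$ and $\theta'$ agree for $\nu$. Then
\[
\sum_{\nu\in\mathcal N}|m_\nu(Z,\theta)-m_\nu(Z',\theta')|=o(1).
\]
\end{lemma}

\begin{proof}
There are at most $n^3$ cells. Both contributions of an inactive cell of $\mathcal N$ are at most $\beta_\nu<n^{-8}$, so these cells may be ignored.

For each active cell, let $w_\nu$ be the number from Lemma~\ref{approx} with $Z_0=Z\cap I_\nu$. By (i) and (ii), the sum over the active cells of $\mathcal N$ is at most $o(1)\sum_\nu w_\nu+O(n^{-3})$. Averaging (i) over constant rules $\theta''$ and using (iii), we get
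\[
(1-o(1))\sum_{\nu\ \mathrm{active}}w_\nu\le\Ex_{\theta''}\sum_\nu m_\nu(Z,\theta'')+O(n^{-3})\le2+o(1).
\]
The last inequality is (\ref{total}) for the interior set $Z$. Hence $\sum_\nu w_\nu=O(1)$.
\end{proof}

\subsection{Proving the Bound}

\begin{proof}[Proof of Theorem~\ref{main}]
For $j=1,\dots,\ell$, let $\mathcal N_j$ be the family of cells with $I_\nu=\{2j-1,2j\}$. These are the cells that pin exactly the path edge $v_{2j-1}v_{2j}$. Define
\[
\Phi_j(\theta)=\sum_{\nu\in\mathcal N_j}m_\nu(\{2j\},\theta),\qquad
\Psi_j(\theta)=\sum_{\nu\in\mathcal N_j}m_\nu(\{2j-1\},\theta).
\]
In Martin's formulation, these would correspond to the weights with which the edge points toward $v_{2\ell+1}$ and toward $v_0$, respectively. We establish four relations among them.

\medskip\noindent\emph{Each edge points in some direction.}
By (\ref{values}) and (\ref{total}), for every rule $\theta$,
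\[
\sum_\nu\Big(m_\nu(\{2j\},\theta)+m_\nu(\{2j-1\},\theta)-m_\nu(\{2j-1,2j\},\theta)-m_\nu(\emptyset,\theta)\Big)=1-o(1).
\]
Cells with three pins contribute $o(1)$, by (\ref{three}). Every other cell outside $\mathcal N_j$ leaves position $2j-1$ or position $2j$ unpinned. Its four terms therefore cancel in pairs, with total error $o(1)$ over all these cells, by Lemma~\ref{local}. Dropping the two subtracted terms for the cells of $\mathcal N_j$ gives
\begin{equation}\label{r1}
\Phi_j(\theta)+\Psi_j(\theta)\ge1-o(1).
\end{equation}

\medskip\noindent\emph{Two edges cannot point toward each other.}
For $j<\ell$, take $Z'=\{2j,2j+1\}$, which has slack $1+\zeta$. By Lemma~\ref{local}, the disjoint families $\mathcal N_j$ and $\mathcal N_{j+1}$ contribute $\Phi_j(\theta)+o(1)$ and $\Psi_{j+1}(\theta)+o(1)$ at $(Z',\theta)$. All contributions are nonnegative, so
\begin{equation}\label{r2}
\Phi_j(\theta)+\Psi_{j+1}(\theta)\le1+\zeta+o(1).
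\end{equation}

\medskip\noindent\emph{The direction is forced when all sampled leaves are at one end.}
Apply Lemma~\ref{local} to $\mathcal N_1$ with $Z=\{1\}$ and $Z'=\{0,1\}$, and to $\mathcal N_\ell$ with $Z=\{2\ell\}$ and $Z'=\{2\ell,2\ell+1\}$. Write $-\one$ and $+\one$ for the rules with all signs equal. The last two lines of (\ref{values}) give
\begin{equation}\label{r3}
\Psi_1(-\one)\le\zeta+o(1),\qquad \Phi_\ell(+\one)\le\zeta+o(1).
\end{equation}

\medskip\noindent\emph{Each edge depends only on its own roots.}
For a spine $\sigma$, let $L_j(\sigma)$ be the union of $J_\nu\cap K$ over the cells $\nu\in\mathcal N_j$ whose prescribed vertices have labels $\sigma_{2j-1}$ and $\sigma_{2j}$, in this order. Define rules $\theta^0=-\one$ and $\theta^1,\dots,\theta^\ell$ by
\[
\theta^j_u(\sigma)=-1\quad\Longleftrightarrow\quad u\in L_1(\sigma)\cap\dots\cap L_j(\sigma).
\]
The vectors $\theta^{j-1}(\sigma)$ and $\theta^j(\sigma)$ coincide on $L_j(\sigma)$. The two rules therefore agree for every cell of $\mathcal N_j$, and Lemma~\ref{local} gives
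\begin{equation}\label{r4}
\Phi_j(\theta^j)=\Phi_j(\theta^{j-1})+o(1).
\end{equation}

We now combine these relations. By (\ref{r1}) and (\ref{r3}), $\Phi_1(\theta^0)\ge1-\zeta-o(1)$. For $j<\ell$, relations (\ref{r1}), (\ref{r2}) and (\ref{r4}) give
\[
\Phi_{j+1}(\theta^j)\ge1-\Psi_{j+1}(\theta^j)-o(1)\ge\Phi_j(\theta^j)-\zeta-o(1)\ge\Phi_j(\theta^{j-1})-\zeta-o(1).
\]
Since $\ell$ is a constant, induction and one more use of (\ref{r4}) yield
\begin{equation}\label{chain}
\Phi_\ell(\theta^\ell)\ge1-\ell\zeta-o(1).
\end{equation}

On the other hand, the lists rarely have a common label. Fix $u\in K$. By Lemma~\ref{celllemma}(b), for each $j$ fewer than $n^{2-\eps/2}$ values of $(\sigma_{2j-1},\sigma_{2j})$ put $u$ in $L_j(\sigma)$. These $\ell$ pairs of positions are disjoint. So $u$ lies in all the lists for at most $n^{2+(2-\eps/2)\ell}$ of the $(1-o(1))n^{2\ell+2}$ spines. Summing over $u$, and using $\ell>2/\eps$,
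\[
\Pr_\sigma\big[L_1(\sigma)\cap\dots\cap L_\ell(\sigma)\ne\emptyset\big]=O(n^{1-\eps\ell/2})=o(1).
\]
Outside this event, $\theta^\ell(\sigma)$ has all signs equal to $+1$. Inside it, the slack for $Z=\{2\ell\}$ is still at most $2$. Hence, by (\ref{r3}),
\[
\Phi_\ell(\theta^\ell)\le\Phi_\ell(+\one)+o(1)\le\zeta+o(1).
\]
Together with (\ref{chain}), this says $1\le(\ell+1)\zeta+o(1)\le\frac45+o(1)$, a contradiction.
\end{proof}

\section{Addressing Other Formulations}

\subsection{Forests, Connected Subgraphs and Arborescences}

Models often require only that a vector dominate a spanning tree, or they use directed cuts. Neither change lowers the exponent. The \emph{dominant} of a polytope is its sum with the nonnegative orthant.

\begin{corollary}\label{others}
Each of the following has extension complexity $|V|^{3-o(1)}$:
\begin{itemize}
\item the forest polytope, the connected spanning subgraph polytope, and the dominant of the spanning tree polytope of the complete graph;
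\item the polytope of spanning arborescences with a given root in the complete digraph, and its dominant.
\end{itemize}
\end{corollary}

\begin{proof}
In each undirected case, adding the equation $t(E)=|V|-1$ gives the spanning tree polytope. In the directed cases, the analogous equation gives the arborescence polytope, which maps onto the spanning tree polytope when opposite arcs are added together. Theorem~\ref{main} gives the lower bounds. The formulations of \cite{Wong,Martin}, with $O(|V|^2)$ further inequalities for domination and variable bounds, have size $O(|V|^3)$.
\end{proof}

\subsection{Symmetric GTSP}

Carr and Simonetti \cite{CS} write the number of times a tour uses edge $e$ as $x_e=y_e+2z_e$. In these variables, a \emph{tour} is a pair of $0/1$ vectors $(y,z)$ with $y+z\le1$, such that $y$ has even degree at every vertex and $y+z$ indicates a connected spanning subgraph. Their formulation requires integrality of $y$ alone. By contrast, Walter \cite{Wal} showed that integrality of $x$ alone cannot describe the set of tours.

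Call a linear system in $y$, $z$ and any further continuous variables a \emph{parity formulation} if every tour extends to a solution, and if $(y,z)$ is a convex combination of tours in every solution with integral $y$. The formulation of \cite{CS} is one. It has size $O(|V|^3)$ when the tree constraints are written as in \cite{Martin} and the parity constraints at each vertex are written in the quadratic-size form of \cite{Yan}.

\begin{corollary}
Every parity formulation of the GTSP on the complete graph has at least $|V|^{3-o(1)}$ inequalities.
\end{corollary}

\begin{proof}
Add the equations $y=0$ and $z(E)=|V|-1$. Every doubled spanning tree remains feasible. Conversely, a convex combination of tours that satisfies these equations uses only tours with $y=0$ whose doubled edges form a spanning tree. The projection onto $z$ is thus the spanning tree polytope.
\end{proof}

\subsection{Sparse Graphs}

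On graphs of bounded degree the dimension bound is linear, and for planar graphs linear size is attained \cite{Wil}. Sparsity alone is not enough for this.

\begin{corollary}\label{sparse}
There are arbitrarily large graphs $(V,E)$ of maximum degree three whose spanning tree polytopes have extension complexity at least $|V|^{3/2-o(1)}$.
\end{corollary}

\begin{proof}
Replace every vertex of the complete graph on $k$ vertices by a path on $k-1$ vertices, each of which receives one of the original incident edges. The new graph has $k(k-1)$ vertices and maximum degree three. Setting $t_e=1$ on all the path edges gives a copy of the spanning tree polytope of the complete graph, so the extension complexity is at least $k^{3-o(1)}$.
\end{proof}

\section{A Note Concerning Subtour Elimination}

The subtour relaxation of the TSP also contains inequalities $t(E(S))\le|S|-1$, and it also has a flow formulation of cubic size. Theorem~\ref{main} does not apply to it. Our test trees have two vertices of very high degree, which lets each tree be tight for exponentially many sets $S$. This is what allowed us to restrict $S$ to the labels in $K$ while hardly changing the distribution of the tree. The degree equations of the TSP exclude such trees, and we do not know whether the subtour relaxation has a formulation of subcubic size.

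Two gaps also remain for spanning trees. We have not removed the $o(1)$ from the exponent, so a saving of, say, a logarithmic factor over Martin's formulation is not excluded. For graphs of bounded degree, the worst-case exponent lies between the $3/2$ of Corollary~\ref{sparse} and the $2$ of Martin's formulation.

\begin{thebibliography}{99}
\small

\bibitem{AFHJW} Aprile, M., Fiorini, S., Huynh, T., Joret, G., Wood, D.R.: Smaller extended formulations for spanning tree polytopes in minor-closed classes and beyond. Electron. J. Combin. 28(4) (2021)

\bibitem{Bon} Bonami, A.: \'Etude des coefficients de Fourier des fonctions de $L^p(G)$. Ann. Inst. Fourier 20, 335--402 (1970)

\bibitem{CS} Carr, R.D., Simonetti, N.: A new integer programming formulation of the graphical traveling salesman problem. arXiv:2006.04933 (2020)

\bibitem{CLRS} Chan, S.O., Lee, J.R., Raghavendra, P., Steurer, D.: Approximate constraint satisfaction requires large LP relaxations. J. ACM 63 (2016)

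\bibitem{CFN} Cornu\'ejols, G., Fonlupt, J., Naddef, D.: The traveling salesman problem on a graph and some related integer polyhedra. Math. Program. 33, 1--27 (1985)

\bibitem{Ed} Edmonds, J.: Matroids and the greedy algorithm. Math. Program. 1, 127--136 (1971)

\bibitem{FMPTW} Fiorini, S., Massar, S., Pokutta, S., Tiwary, H.R., de Wolf, R.: Exponential lower bounds for polytopes in combinatorial optimization. J. ACM 62 (2015)

\bibitem{GJW} G\"o\"os, M., Jain, R., Watson, T.: Extension complexity of independent set polytopes. SIAM J. Comput. 47 (2018)

\bibitem{GLMWZ} G\"o\"os, M., Lovett, S., Meka, R., Watson, T., Zuckerman, D.: Rectangles are nonnegative juntas. SIAM J. Comput. 45 (2016)

\bibitem{GPW} G\"o\"os, M., Pitassi, T., Watson, T.: Query-to-communication lifting for BPP. In: Proc. FOCS (2017)

\bibitem{KT1} Khoshkhah, K., Theis, D.O.: Fooling sets and the spanning tree polytope. Inform. Process. Lett. 132 (2018)

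\bibitem{KT2} Khoshkhah, K., Theis, D.O.: On the combinatorial lower bound for the extension complexity of the spanning tree polytope. Oper. Res. Lett. 46 (2018)

\bibitem{KMR} Kothari, P.K., Meka, R., Raghavendra, P.: Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs. In: Proc. STOC (2017)

\bibitem{KZ} Kupavskii, A., Zakharov, D.: Spread approximations for forbidden intersections problems. Adv. Math. 445 (2024)

\bibitem{Martin} Martin, R.K.: Using separation algorithms to generate mixed integer model reformulations. Oper. Res. Lett. 10, 119--128 (1991)

\bibitem{OD} O'Donnell, R.: Analysis of Boolean Functions. Cambridge University Press (2014)

\bibitem{Roth} Rothvoss, T.: The matching polytope has exponential extension complexity. J. ACM 64 (2017)

\bibitem{Wal} Walter, M.: The graphical traveling salesperson problem has no integer programming formulation in the original space. arXiv:2106.10097 (2021)

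\bibitem{Wil} Williams, J.C.: A linear-size zero-one programming model for the minimum spanning tree problem in planar graphs. Networks 39, 53--60 (2002)

\bibitem{Wong} Wong, R.T.: Integer programming formulations of the traveling salesman problem. In: Proc. IEEE International Conference on Circuits and Computers, 149--152 (1980)

\bibitem{Yan} Yannakakis, M.: Expressing combinatorial optimization problems by linear programs. J. Comput. System Sci. 43, 441--466 (1991)

\end{thebibliography}

\end{document}
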